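\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb P}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\im}{\operatorname{im}}

\begin{document}

\title[Abel--Jacobi maps and the integral Tate conjecture]{Abel--Jacobi maps and the integral Tate conjecture in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

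\begin{abstract}
The Tate conjecture is shown to imply that the $\ell$-adic Abel--Jacobi maps of every smooth projective variety over $\bar \F_p$ are surjective, and that the integral Tate conjecture holds up to a constant that depends neither on $\ell\neq p$ nor on the finite extension of the ground field. For Kuga--Sato varieties, surjectivity is proven unconditionally.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over $k=\bar \F_p$, with a model $X_\F$ over a finite subfield $\F\subset k$, and let $\ell\neq p$ be a prime. The target of the cycle class map
\begin{align}\label{eq:cl}
\CH^n(X_\F)\otimes \Z_\ell\longrightarrow H^{2n}(X_\F,\Z_\ell(n))
\end{align}
sits in an exact sequence
\begin{align}\label{eq:HS}
0\to H^1(\F,H^{2n-1}(X,\Z_\ell(n)))\to H^{2n}(X_\F,\Z_\ell(n))\to H^{2n}(X,\Z_\ell(n))^{\Gal(k/\F)}\to 0 .
\end{align}
The group on the left is finite, so the Tate conjecture makes no direct prediction about it. Its order is however unbounded as $\F$ grows, unless $b_{2n-1}(X)=0$. In the limit over $\F$, the restriction of \eqref{eq:cl} to homologically trivial cycles gives the $\ell$-adic Abel--Jacobi map
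\begin{align}\label{eq:AJ}
\CH^n(X)_{\hom}\longrightarrow H^{2n-1}(X,\Z_\ell(n))\otimes \Q_\ell/\Z_\ell .
\end{align}

The complex analogue of \eqref{eq:AJ} is usually far from surjective. Schoen \cite{Sch95,Sch99} took up the question whether \eqref{eq:AJ} is nevertheless always surjective. He deduced this from the Tate conjecture when $\dim X\leq 4$ and $p>2$, for all but finitely many $\ell$. We remove all three restrictions. By the Tate conjecture in characteristic $p$ we mean Tate's conjecture on the poles of the zeta function, for all smooth projective varieties over finite fields of characteristic $p$; see Section \ref{subsec:tate}.

\begin{theorem}\label{thm:AJ}
Assume the Tate conjecture in characteristic $p$. Then the Abel--Jacobi map \eqref{eq:AJ} is surjective for every smooth projective variety $X$ over $\bar\F_p$, every $n$ and every prime $\ell\neq p$.
\end{theorem}

The same argument controls \eqref{eq:cl} over all finite fields at once.

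\begin{theorem}\label{thm:integral}
Assume the Tate conjecture in characteristic $p$, and let $X_\F$ be as above. There is an integer $c\geq 1$ which annihilates the cokernel of
$$
\CH^n(X_{\F'})\otimes \Z_\ell\longrightarrow H^{2n}(X_{\F'},\Z_\ell(n))
$$
for every finite extension $\F'/\F$, every $n$ and every prime $\ell\neq p$. In particular, if $\ell\nmid pc$, then all these maps are surjective.
\end{theorem}

One cannot take $c=1$, because both outer terms of \eqref{eq:HS} may contain non-algebraic classes \cite{CTS,SS24}. For a single field $\F'$, the existence of $c$ follows quickly from the Tate conjecture and Gabber's theorem on torsion, cf.\ \cite{MR}. The content of the theorem is the uniformity in $\F'$. The closest earlier result is due to Scavia and Suzuki \cite{SS26}, who prove the last assertion of Theorem \ref{thm:integral} for one-cycles and for cycles of codimension two. For one-cycles on liftable varieties in odd characteristic they need only the Tate conjecture for surfaces, whereas we use it in all dimensions.

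Theorems \ref{thm:AJ} and \ref{thm:integral} are conditional, and we do not prove that \eqref{eq:AJ} is surjective in general without the Tate conjecture. In the following case, the cycles that we need are known to exist.

\begin{theorem}\label{thm:abelian}
Let $f\colon X\to B$ be a morphism from a smooth projective variety onto a smooth projective curve over $\bar\F_p$, and let $\ell\neq p$. Assume the following.
\begin{enumerate}
\item Over a dense open subset $U\subset B$, the variety $X$ is a fibre power of an abelian scheme $A\to U$ of relative dimension $g$ whose $\ell$-adic monodromy group is Zariski dense in $\Sp_{2g}$.
\item Each irreducible component of a singular fibre of $f$ is the image of a smooth projective variety with no $\Q_\ell$-cohomology in odd degrees.
\end{enumerate}
Then \eqref{eq:AJ} is surjective for all $n$.
\end{theorem}

This applies to Deligne's desingularization \cite{Del69} of any fibre power of a non-isotrivial semistable elliptic surface, where the components in question are images of toric varieties. In particular, it covers Kuga--Sato varieties of all dimensions. Threefolds of this kind were studied in \cite{Sch95,Sch99}.

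\begin{corollary}\label{cor:griffiths}
Let $X$ be a smooth projective variety over $\bar \F_p$ with a model over $\F_q$. Assume either the Tate conjecture in characteristic $p$, or that $X$ is as in Theorem \ref{thm:abelian}. Let $r$ be the number of eigenvalues of the geometric Frobenius on $H^{2n-1}(X,\Q_\ell)$, counted with multiplicity, that are not divisible by $q^{n-1}$. Then the Griffiths group of codimension $n$ cycles on $X$ surjects onto $(\Q_\ell/\Z_\ell)^r$.
\end{corollary}

The framework of our proofs is Schoen's \cite{Sch95,Sch98,Sch99}, which was recently streamlined in \cite{SS26}. One fibres $X$ over a curve and uses Chebotarev's theorem to find fibres with a Tate class whose Abel--Jacobi invariant is large. The difficulty in higher codimension is that a Tate class on a fibre only becomes algebraic after multiplication by an integer. This integer depends on the fibre and may kill the invariant, which is torsion. For divisors on the fibres, the Kummer sequence rules this out.

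We therefore do not apply the Tate conjecture fibre by fibre to construct these classes. We use it to find a single cycle on a fibre power of the whole family, and we contract this cycle with copies of the graph of Frobenius on each closed fibre. The resulting classes are the values of one polynomial map at the Frobenius elements, and they have no denominators. Invariant theory provides a nonzero map of this kind as soon as zero is a weight of the monodromy representation. The basic example is the map which sends $g\in \operatorname{SO}(W)$, with $\dim W=2m+1$, to $(g-g^t)^{\wedge m}\in \Lambda^{2m}W\simeq W$.

\section{Preliminaries}

\subsection{Conventions}
Varieties are integral and defined over $k=\bar \F_p$. A subscript $\F$ indicates a model over a finite field, which we enlarge when necessary. The prime $\ell$ is different from $p$, and ``for large $\ell$'' means for all but finitely many $\ell$. We fix an isomorphism $\Z_\ell(1)\simeq\Z_\ell$ over $k$ and omit Tate twists where the Galois action plays no role. The letter $R$ stands for $\Q_\ell$ or $\F_\ell$. By Gabber \cite{Gab}, the $\Z_\ell$-cohomology of a smooth projective variety is torsion-free for large $\ell$.

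\subsection{The Tate conjecture}\label{subsec:tate}
The Tate conjecture in characteristic $p$ asserts that for every smooth projective $S_\F$ and every $m$, the order of the pole of $\zeta(S_\F,s)$ at $s=m$ is the rank of the group of codimension $m$ cycles on $S_\F$ modulo numerical equivalence. By \cite[Theorem 2.9]{Tate}, it implies for every $\ell$ that homological and numerical equivalence agree rationally, and that the generalized $1$-eigenspace of Frobenius on $H^{2m}(S,\Q_\ell(m))$ is obtained from this group by tensoring with $\Q_\ell$. We record two standard consequences.

\begin{lemma}\label{lem:lefschetz}
Assume the Tate conjecture. Let $L$ be an ample class on a smooth projective variety $X$ of dimension $d$, and let $1\leq j\leq d$. There is $\Lambda_j\in \CH^{d-j}(X\times X)_\Q$ with $L^j\Lambda_jL^j=L^j$ on $H^\ast(X,\Q_\ell)$ for all $\ell$. It is inverse to $L^j\colon H^{d-j}(X,R)\to H^{d+j}(X,R)$ if $R=\Q_\ell$, or if $R=\F_\ell$ and $\ell$ is large.
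\end{lemma}

\begin{proof}
Modulo numerical equivalence, this is a linear equation for $\Lambda_j$ with rational coefficients. By the hard Lefschetz theorem \cite[4.1.1]{Del80}, it has a Galois-invariant solution in $\ell$-adic cohomology. Hence it has a solution over $\Q_\ell$, and so over $\Q$. The last claim follows from hard Lefschetz, and for $R=\F_\ell$ from the fact that $\Lambda_j$ is $\ell$-integral and $H^\ast(X,\Z_\ell)$ is torsion-free for large $\ell$.
\end{proof}

\begin{lemma}\label{lem:spread}
Assume the Tate conjecture. Let $h\colon \mathcal S\to U$ be a smooth projective morphism with connected fibres to a smooth affine curve. Any element of $H^0(U,R^{2m}h_\ast\Q_\ell(m))$ that is fixed by an open subgroup of $\Gal(k/\F)$ is a $\Q_\ell$-linear combination of classes of cycles on $\mathcal S$.
\end{lemma}

\begin{proof}
By \cite{dJ}, there is an alteration $S\to \mathcal S$ such that $S$ is open in a smooth projective variety $\bar S$. Consider the maps
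$$
H^{2m}(\bar S,\Q_\ell)\to H^{2m}(S,\Q_\ell)\to H^{2m}(\mathcal S,\Q_\ell)\to H^0(U,R^{2m}h_\ast\Q_\ell).
$$
The second one is the pushforward, which is surjective, and the third is surjective because $U$ is an affine curve. The cokernel of the first map has weights $>2m$, while the last group has weight $2m$. So the composition is surjective. After twisting, it is then surjective on generalized $1$-eigenspaces, and we apply the Tate conjecture to $\bar S$.
\end{proof}

\subsection{Abel--Jacobi maps}\label{subsec:AJ}
Let $X$ be smooth projective and put $T=T^n(X):=H^{2n-1}(X,\Z_\ell(n))$. A cycle is called homologically trivial if its class in $H^{2n}(X,\Z_\ell(n))$ vanishes. Let $\sigma_\F$ be the arithmetic Frobenius of $\F$. By the Weil conjectures, $\sigma_\F-1$ is invertible on $T\otimes\Q_\ell$. From \eqref{eq:HS} we get a map to a finite group
$$
a_\F\colon \CH^n(X_\F)_{\hom}\longrightarrow H^1(\F,T)=T/(\sigma_\F-1)T .
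$$
It commutes with correspondences. For $\F\subset \F'$, pushforward along $X_{\F'}\to X_\F$ corresponds to the projection $T/(\sigma_{\F'}-1)T\to T/(\sigma_\F-1)T$, see \cite[\S 2]{SS26}. The map \eqref{eq:AJ} sends a cycle $z$ defined over $\F$ to $(\sigma_\F-1)^{-1}a_\F(z)$.

We define
$$
M^n(X):=\{v\in T\mid v \bmod (\sigma_{\F'}-1)T\ \text{ lies in }\im(a_{\F'})\text{ for all finite }\F'/\F\}.
$$
This is a $\Z_\ell$-submodule of $T$. By the compatibility with pushforward, it does not change if we enlarge $\F$, so it is independent of the model. We write $M^n(X)_R$ for the $R$-span of its image in $H^{2n-1}(X,R)$.

\begin{lemma}\label{lem:M}
\begin{enumerate}
\item A map $T^m(X')\to T^n(X)$ induced by an integral correspondence sends $M^m(X')$ to $M^n(X)$.
\item $M^1(X)=T^1(X)$.
\item If $M^n(X)$ has finite index in $T^n(X)$, then \eqref{eq:AJ} is surjective.
\end{enumerate}
\end{lemma}

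\begin{proof}
Item (1) holds because the correspondence is defined over a finite field. For $n=1$, the Kummer sequence shows that \eqref{eq:cl} is injective with torsion-free cokernel. So the finite group $H^1(\F,T)$ consists of classes of torsion line bundles, which gives (2). For (3), let $x\in T\otimes\Q_\ell$. Since $M^n(X)$ is open, $(\sigma_{\F'}-1)x$ is the image of an element of $M^n(X)$ for some $\F'$. This element represents $a_{\F'}(z)$ for some $z$, and \eqref{eq:AJ} maps $z$ to the class of $x$.
\end{proof}

\subsection{Covariants}
The next lemma is a weak form of results of Kostant and Richardson, see \cite{Ric}.

\begin{lemma}\label{lem:covariant}
Let $G\subset \GL(H)$ be a connected semisimple group over $\Q_\ell$, possibly trivial, and let $W$ be a representation of $G$ such that zero is a weight of $W\otimes\bar\Q_\ell$. Then there is a homogeneous polynomial map $\phi\colon \End(H)\to W$ which is $G$-equivariant for the conjugation action and does not vanish identically on $G$.
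\end{lemma}

\begin{proof}
The space of equivariant maps commutes with field extension, so we may work over $\bar\Q_\ell$. Let $D\subset G$ be a maximal torus, let $w\in W^D$ be nonzero, and let $s\in D$ be an element with centralizer $D$. The conjugacy class $C\simeq G/D$ of $s$ is closed in $G$, and $G\subset \operatorname{SL}(H)$ is closed in $\End(H)$. The map $gsg^{-1}\mapsto gw$ is an element of $(\mathcal O(C)\otimes W)^G$. As $G$ is reductive, it lifts to $(\mathcal O(\End H)\otimes W)^G$. Some homogeneous component of the lift is nonzero at $s$.
\end{proof}

\section{Cycles obtained from graphs of Frobenius}\label{sec:frobenius}

No conjecture is used in this section. Let $X$ be smooth projective of dimension $d$, and let $f\colon X\to B$ be a surjection with connected fibres onto a smooth projective curve. Let $U\subset B$ be a dense affine open subset over which $f$ is smooth, and let $i\colon Y\hookrightarrow X$ be the fibre over a base point of $U$. Put $\Pi:=\pi_1(U)$, let $\rho_R$ be its action on $H^\ast(Y,R)$, and let
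$$
K_R:=\ker\big(i_\ast\colon H^{2n-2}(Y,R)\to H^{2n}(X,R)\big).
$$
We drop the index if $R=\Q_\ell$. Let $G$ be the Zariski closure of $\rho(\Pi)$. Its identity component $G^0$ is semisimple by \cite[1.3.9 and 3.4.1]{Del80}. The Lie algebra of the $\ell$-adic Lie group $\rho(\Pi)$ has the same derived algebra as its algebraic hull $\operatorname{Lie}(G)$, and so it equals $\operatorname{Lie}(G)$. Hence all continuous finite-dimensional $\Q_\ell$-representations of $\rho(\Pi)$ are semisimple. In particular,
\begin{align}\label{eq:H1}
H^1(\rho(\Pi),K^\vee)=0 .
\end{align}

Fix an open normal subgroup $\Pi'\subset \Pi$, with associated pointed cover $U'\to U$. Let $\mathcal Y^m$ be the $m$-th fibre power of $X\times_BU'$ over $U'$.

A degree-preserving endomorphism $g$ of $H^\ast(Y,\Q_\ell)$ corresponds to a class $[g]\in H^{2d-2}(Y\times Y,\Q_\ell)$, normalized so that the graph of a morphism $h\colon Y\to Y$ has class $[h^\ast]$. Let $j\geq 0$, and let $\pr$ be the projection from $Y^{2j+1}=Y\times(Y\times Y)^j$ to the first factor. A class $u$ of degree $2n-2+2j(d-1)$ on $Y^{2j+1}$ defines
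$$
\phi_u(g):=\pr_\ast\big(u\cup(1\times [g]\times\dots\times[g])\big)\in H^{2n-2}(Y,\Q_\ell).
$$
This is a homogeneous polynomial of degree $j$ in $g$. By Poincar\'e duality and the K\"unneth formula, every $G^0$-equivariant homogeneous polynomial of degree $j$ with values in $H^{2n-2}(Y,\Q_\ell)$ arises in this way from a $G^0$-invariant class $u$.

For an integral cycle $Z\in \CH^{n-1+j(d-1)}(\mathcal Y^{2j+1})$, we put $\phi_Z:=\phi_u$, where $u$ is the class of $Z$ on the fibre $Y^{2j+1}$. If $H^\ast(Y,\Z_\ell)$ is torsion-free, then $\phi_Z$ has coefficients in $\Z_\ell$. We call $Z$ \emph{admissible} if $\phi_Z$ takes values in $K$.

Choose a finite field $\F$ over which $f$, $U'$ and $Z$ are defined. Then $\rho$ extends to $\pi_1(U_\F)$, and for $\sigma\in \pi_1(U'_\F)$ we abbreviate
$$
\phi_Z(\sigma):=\phi_Z(\rho(\sigma)^{-1}).
$$
Suppose that $\sigma$ is the arithmetic Frobenius element attached to a point of $U'(k)$ and a path from it to the base point. Let $\F_\sigma$ be the field of definition of this point, let $Y_\sigma$ be the fibre over it, and let $\Gamma_\sigma$ be the graph of the Frobenius endomorphism of $Y_\sigma$ relative to $\F_\sigma$. This endomorphism acts on cohomology as $\sigma^{-1}$. Thus the integral cycle
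\begin{align}\label{eq:z}
z_\sigma:=\pr_\ast\big(Z|_{Y_\sigma^{2j+1}}\cdot(Y_\sigma\times\Gamma_\sigma\times\dots\times\Gamma_\sigma)\big)\in \CH^{n-1}(Y_\sigma)
\end{align}
is defined over $\F_\sigma$, and its class, transported along the path, is $\phi_Z(\sigma)$.

The graph $\Gamma_f\subset X\times U$ of $f$ is a divisor that is smooth over $U$. Its relative Gysin sequence is a sequence of lisse sheaves on $U_\F$. Its stalk is an exact sequence of $\pi_1(U_\F)$-modules
\begin{align}\label{eq:gysin}
T^n(X)\xrightarrow{\ \res\ } E\xrightarrow{\ \partial\ } H^{2n-2}(Y,\Z_\ell(n-1))\xrightarrow{\ i_\ast\ } H^{2n}(X,\Z_\ell(n)),
\end{align}
where $E:=H^{2n-1}(X\setminus Y,\Z_\ell(n))$.

\begin{proposition}\label{prop:limit}
Let $t$ be the order of the torsion subgroup of $H^{2n}(X,\Z_\ell)$. Let $Z$ be admissible and let $\gamma\in \Pi'$. Then there is $x\in E$ such that $\partial x$ has image $t\,\phi_Z(\gamma)$ in $H^{2n-2}(Y,\Q_\ell)$, and
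$$
\gamma x-x\in \res(M^n(X)).
$$
\end{proposition}

\begin{proof}
By Chebotarev's theorem, $\gamma$ is the limit of a sequence of Frobenius elements $\sigma$ in $\pi_1(U'_\F)$. Since $Z$ is admissible, the pushforward $z'_\sigma$ of $t z_\sigma$ to $X$ is homologically trivial. By \eqref{eq:gysin}, the class of $tz_\sigma$ is thus $\partial x_\sigma$ for some $x_\sigma\in E$. Up to sign, $a_{\F_\sigma}(z'_\sigma)$ is the extension class obtained from the localization sequence for the support of $z'_\sigma$, see \cite[9.4]{Jan}. That sequence maps to \eqref{eq:gysin}, and so $\pm a_{\F_\sigma}(z'_\sigma)$ has a representative $v_\sigma\in T:=T^n(X)$ with
$$
\res(v_\sigma)=\sigma x_\sigma-x_\sigma .
$$
The modules $E$ and $T$ are compact. After passing to a subsequence, we may thus assume that $x_\sigma\to x$ and $v_\sigma\to v$. By continuity, $\partial x$ has image $t\,\phi_Z(\gamma)$ and $\res(v)=\gamma x-x$.

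It remains to see that $v\in M^n(X)$. Let $\F'/\F$ be finite. The degrees $[\F_\sigma:\F]$ tend to zero in $\hat\Z$, because $\gamma$ lies in the geometric fundamental group. So for $\sigma$ far enough in the sequence, we have $\F'\subset\F_\sigma$, and $v-v_\sigma$ lies in the open subgroup $(\sigma_{\F'}-1)T$. Then $v$ represents the image under $a_{\F'}$ of the pushforward of $\pm z'_\sigma$ to $X_{\F'}$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $R=\Q_\ell$ or $R=\F_\ell$. In the second case, suppose that $H^\ast(X,\Z_\ell)$ and $H^\ast(Y,\Z_\ell)$ are torsion-free and that $\ell\nmid[\Pi:\Pi']$. Assume the following.
\begin{enumerate}
\item The $R[\Pi]$-module $K_R$ is generated by the images of the classes $\phi_Z(\gamma)$, where $Z$ is admissible and $\gamma\in \Pi'$.\label{item:generate}
\item $H^1(\rho_R(\Pi),K_R^\vee)=0$.\label{item:H1}
\item There are classes $\mu_s\in H^{2n-2}(X,R)$ whose restrictions to $Y$ form a basis of a complement of $K_R$, such that $\mu_s\cup f^\ast H^1(B,R)\subset M^n(X)_R$ for all $s$.\label{item:constant}
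\end{enumerate}
Put $e:=2d-2n+1$. If $\lambda\in H^e(X,R)$ is orthogonal to $M^n(X)_R$ and vanishes on $Y$, then $\lambda$ vanishes on $X_U:=f^{-1}(U)$.
\end{proposition}

\begin{proof}
Since $\lambda|_Y=0$, the linear form $\langle -,\lambda\rangle$ on $H^{2n-1}(X,R)$ kills $i_\ast H^{2n-3}(Y,R)$, which is the kernel of the restriction to $X\setminus Y$. We push out the Gysin sequence with $R$-coefficients along this form and obtain an extension of $\Pi$-modules
\begin{align}\label{eq:extension}
0\longrightarrow R\longrightarrow E_\lambda\longrightarrow K_R\longrightarrow 0 .
\end{align}

We first show that \eqref{eq:extension} splits. For $\nu\in\ker\rho_R$, the endomorphism $\nu-1$ of $E_\lambda$ is given by a linear form $\kappa_\nu\in K_R^\vee$, and $\nu\mapsto\kappa_\nu$ is a $\Pi$-equivariant homomorphism. Let $Z$ be admissible, let $\gamma\in\Pi'$, and let $w\in K_R$ be the image of $\phi_Z(\gamma)$. As $\lambda$ is orthogonal to $M^n(X)_R$ and $t$ is invertible in $R$, Proposition \ref{prop:limit} shows that $\gamma$ fixes one lift of $w$ to $E_\lambda$, and hence every lift. If $\nu\in\Pi'\cap\ker\rho_R$, then $\phi_Z(\nu\gamma)$ also has image $w$, so $\nu\gamma$ fixes these lifts as well. Therefore $\kappa_\nu(w)=0$.

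The common kernel of the forms $\kappa_\nu$ with $\nu\in\Pi'\cap\ker\rho_R$ is stable under $\Pi$, because this subgroup is normal. By \eqref{item:generate}, all these forms vanish. Since $[\Pi:\Pi']$ is invertible in $R$, we get $\kappa_\nu=0$ for all $\nu\in\ker\rho_R$. Thus $\Pi$ acts on $E_\lambda$ through $\rho_R(\Pi)$, and \eqref{eq:extension} splits by \eqref{item:H1}.

A splitting extends $\langle-,\lambda\rangle$ to a $\Pi$-invariant linear form on $H^{2n-1}(X\setminus Y,R)$. By Poincar\'e duality, this is a $\Pi$-invariant class in $H^e_c(X\setminus Y,R)$ that maps to $\lambda$. Let $\iota$ be the inclusion of the complement of $\Gamma_f$ into $X\times U$, and let $h\colon X\times U\to U$ be the projection. Our class is a global section of $R^eh_\ast \iota_!R$. As $U$ is an affine curve, it lifts to $H^e(X\times U,\iota_!R)$. The image of the lift in
$$
H^e(X\times U,R)=H^e(X,R)\oplus \big(H^{e-1}(X,R)\otimes H^1(U,R)\big)
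$$
has first component $\lambda$, and it vanishes on $\Gamma_f\simeq X_U$. Hence
$$
\lambda|_{X_U}\in H^{e-1}(X,R)\cup f^\ast H^1(U,R).
$$

The space $K_R$ is the annihilator of the image $I$ of $H^{e-1}(X,R)\to H^{e-1}(Y,R)$. By \eqref{item:constant}, we can therefore pick $\mu'_s\in H^{e-1}(X,R)$ whose restrictions form the basis of $I$ dual to the classes $\mu_s|_Y$. If a class $\mu'$ vanishes on $Y$, then $\mu'\cup f^\ast H^1(U,R)$ lies in the second step of the Leray filtration of $X_U\to U$, which is zero. It follows that
$$
\lambda|_{X_U}=\sum_s\mu'_s\cup f^\ast\beta_s\qquad\text{with }\beta_s\in H^1(U,R).
$$
By the projection formula, $\beta_s$ is the restriction of $f_\ast(\mu_s\cup\lambda)\in H^1(B,R)$. By \eqref{item:constant}, the latter class is orthogonal to $H^1(B,R)$. So $\beta_s=0$ for all $s$.
\end{proof}

\section{Lefschetz pencils}\label{sec:pencils}

In this section we assume the Tate conjecture. Let $X$ be smooth projective of dimension $d=2n-1\geq 3$, and suppose that $b_{2n-2}(X)$ is odd. Fix a prime $\ell_0\neq p$. We embed $X$ by a class $L$ that is twice a very ample class, and choose a general pencil of hyperplane sections. It is a Lefschetz pencil by \cite[XVII]{SGA7}. Let $\tau\colon\tilde X\to X$ be the blow-up of its base locus. We apply the notation of Section \ref{sec:frobenius} to $f\colon\tilde X\to\CP^1$, except that $i$ now denotes the inclusion of $Y$ into $X$. Put
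$$
W_R:=\ker\big(i_\ast\colon H^{2n-2}(Y,R)\to H^{2n}(X,R)\big),\qquad W:=W_{\Q_\ell}.
$$
By the blow-up formula and the weak Lefschetz theorem, $H^{2n-2}(\tilde X,R)$ and $H^{2n-2}(X,R)$ have the same image in $H^{2n-2}(Y,R)$. Passing to annihilators, we get $K_R=W_R$.

We use the following facts from \cite[XV, XVIII]{SGA7} and \cite[\S\S4.1--4.4]{Del80}.

\begin{itemize}
\item[(L1)] There is an orthogonal decomposition $H^\ast(Y,\Q_\ell)=W\oplus i^\ast H^\ast(X,\Q_\ell)$, and $i_\ast$ is injective on the second summand.
\item[(L2)] For $\ell=\ell_0$, the group $\Pi$ acts absolutely irreducibly on $W$. (For $p=2$ one uses that the pencil is general, so that it has the same monodromy group as the family of all smooth hyperplane sections.)
\item[(L3)] If $2$ is invertible in $R$, then a class in $H^{2n-1}(\tilde X,R)$ that vanishes on $Y$ vanishes on every fibre of $f$. Indeed, at a singular fibre with vanishing cycle $\delta$, the kernel of the specialization map in degree $2n-1$ is the cokernel of $\langle-,\delta\rangle\colon H^{2n-2}(Y,R)\to R$, and $\langle\delta,\delta\rangle=\pm2$.
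\end{itemize}

The representations $W$ form a pure compatible system as $\ell$ varies. The dimension of $\End_\Pi(W)$ is the number of reciprocal poles of weight two of the $L$-function of $W\otimes W^\vee$, and so it is independent of $\ell$. As $W$ is semisimple, (L2) therefore holds for all $\ell$.

Let $\Lambda_1$ be as in Lemma \ref{lem:lefschetz}, and let $P$ be the rational correspondence on $\tilde X_U\times_U\tilde X_U$ given by the diagonal minus the pullback of $\Lambda_1$. It acts on $H^\ast(Y,\Q_\ell)$ as $1-i^\ast\Lambda_1i_\ast$. By (L1) and $L\Lambda_1L=L$, this is the projector onto $W$, for every $\ell$. For large $\ell$, the cycle $\Lambda_1$ is $\ell$-integral and the cohomology of $X$ and $Y$ is torsion-free. The decomposition in (L1) then also holds over $\Z_\ell$ and over $\F_\ell$.

\begin{lemma}\label{lem:odd}
The dimension of $W$ is odd.
\end{lemma}

\begin{proof}
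The Euler characteristic $\chi(Y)=\deg\big(c(T_X)\cdot L/(1+L)\big)$ is even, because $L$ is divisible by two. By Poincar\'e duality, $b_{2n-2}(Y)$ is even. Now use $\dim W=b_{2n-2}(Y)-b_{2n-2}(X)$.
\end{proof}

\begin{lemma}\label{lem:Z}
Fix $\ell$ and let $\Pi':=\rho^{-1}(G^0)$. There is an admissible cycle $Z$ on some $\mathcal Y^{2j+1}$ and an element $\gamma\in\Pi'$ with $\phi_Z(\gamma)\neq0$. Moreover, $Z$ can be chosen so that its class on $Y^{2j+1}$ lies in $W^{\otimes(2j+1)}$ for all primes different from $p$.
\end{lemma}

\begin{proof}
By (L1), we may view $G$ as a subgroup of the orthogonal group $\operatorname O(W)$. The weights of $G^0$ on $W$ are thus symmetric under negation, and so zero is a weight by Lemma \ref{lem:odd}. Lemma \ref{lem:covariant}, with $H=W$, gives a $G^0$-invariant class
$$
u\in W^{\otimes(2j+1)}\subset H^{(2n-2)(2j+1)}(Y^{2j+1},\Q_\ell)
$$
such that $\phi_u$ does not vanish identically on $G^0$. Since $\rho(\Pi')$ is Zariski dense in $G^0$, we have $\phi_u(\gamma)\neq0$ for some $\gamma\in\Pi'$.

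The group $\pi_1(U_\F)$ acts on $W(n-1)$ through the normalizer of $G$ in $\operatorname O(W)$. As $G$ is reductive, $G$ and its centralizer generate a subgroup of finite index in this normalizer. The centralizer is $\{\pm1\}$ by (L2). Hence an open subgroup of $\pi_1(U_\F)$ acts through $G^0$, and so it fixes $u\in W(n-1)^{\otimes(2j+1)}$.

By Lemma \ref{lem:spread}, $u$ is a $\Q_\ell$-linear combination of classes of cycles on $\mathcal Y^{2j+1}$. We apply $P$ in each factor, which does not change $u$, and clear denominators. This writes $u$ as a linear combination of classes of integral cycles $Z$ that satisfy the last condition of the lemma. These cycles are admissible, and one of them has $\phi_Z(\gamma)\neq0$.
\end{proof}

To use the same cycle for almost all primes, we compare arithmetic and geometric monodromy modulo $\ell$.

\begin{lemma}\label{lem:group}
Let $V$ be a $b$-dimensional $\F_\ell$-vector space with a nondegenerate symmetric bilinear form. Let $N\subset \operatorname O(V)$ be a subgroup, and let $\Sigma\subset N$ be an absolutely irreducible normal subgroup with cyclic quotient. Then $[N:\Sigma]$ is bounded in terms of $b$ alone.
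\end{lemma}

\begin{proof}
By Larsen and Pink \cite[Theorem 0.2]{LP}, $N$ has normal subgroups $N_3\subset N_2\subset N_1$ such that $[N:N_1]$ is bounded in terms of $b$, the group $N_1/N_2$ is a product of finite simple groups of Lie type, $N_2/N_3$ is abelian of order prime to $\ell$, and $N_3$ is an $\ell$-group. Irreducibility forces $N_3=1$. Since $N_1/N_2$ is perfect, $N_1$ and $N_2$ have the same image in the cyclic group $N/\Sigma$. It is thus enough to bound the exponent of this image.

The group $\Sigma$ permutes the characters of $N_2$ that occur in $V\otimes\bar\F_\ell$. So it acts on $N_2$ through a group $S$ of order at most $b!$. For $x\in N_2$, the element $\prod_{s\in S}s(x)$ commutes with $\Sigma$ and hence equals $\pm1$. It is congruent to $x^{|S|}$ modulo $\Sigma$. Therefore $x^{2|S|}\in\Sigma$.
\end{proof}

\begin{lemma}\label{lem:mod-l}
Let $\Pi'$ and $Z$ be given by Lemma \ref{lem:Z} for the prime $\ell_0$. Then the following holds for large $\ell$ and $R=\F_\ell$.
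\begin{enumerate}
\item The $\Pi$-module $W_R$ is absolutely irreducible, and $H^1(\rho_R(\Pi),W_R^\vee)=0$.
\item There is $\gamma\in\Pi'$ such that $\phi_Z(\gamma)$ is nonzero modulo $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cadoret, Hui and Tamagawa \cite[Theorems 1.1 and 1.3]{CHT} prove that for large $\ell$, the group $\Pi$ acts semisimply on $H^\ast(Y,\F_\ell)$, and that every $\Pi$-equivariant endomorphism of $H^\ast(Y,\F_\ell)$ lifts to one of $H^\ast(Y,\Z_\ell)$. Together with (L2) and the integral form of (L1), this shows that $W_R$ is absolutely irreducible. By Nori \cite[Theorem E]{Nori}, we have $H^1(\Sigma,\F_\ell^b)=0$ for every subgroup $\Sigma\subset\GL_b(\F_\ell)$ that acts semisimply, once $\ell$ is large in terms of $b$. As $\rho_R(\Pi)$ acts faithfully on $W_R^\vee$, this proves (1).

For (2), fix a field of definition $\F$ for $f$, $U'$ and $Z$. By Lemma \ref{lem:group}, the image of $\Pi'$ in $\operatorname O(W_R(n-1))$ has index at most $m$ in the image of $\pi_1(U'_\F)$, for some $m$ independent of $\ell$. So if the image of $\sigma\in\pi_1(U'_\F)$ in $\hat\Z$ is divisible by $m!$, then $\sigma$ acts on $W_R(n-1)$ like some element of $\Pi'$.

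By Lemma \ref{lem:Z} and Chebotarev's theorem, there is a Frobenius element $\sigma$ with this divisibility property such that $\phi_Z(\sigma)\neq0$ for the prime $\ell_0$. By the Tate conjecture, the cycle $z_\sigma$ from \eqref{eq:z} is then numerically nontrivial. Hence its class $\phi_Z(\sigma)$ is nonzero modulo $\ell$ for large $\ell$. For each such $\ell$, there is $\gamma\in\Pi'$ such that $\sigma$ and $\gamma$ agree on $W_R$ up to a nonzero scalar. Since $\phi_Z$ is homogeneous and depends only on the action on $W$, the class $\phi_Z(\gamma)$ is nonzero modulo $\ell$.
\end{proof}

\begin{proposition}\label{prop:middle}
If $R=\Q_\ell$, or if $R=\F_\ell$ and $\ell$ is large, then
$$
H^{2n-1}(X,R)=M^n(X)_R+i_\ast H^{2n-3}(Y,R).
$$
\end{proposition}

\begin{proof}
The hypotheses of Proposition \ref{prop:criterion} hold for $f\colon\tilde X\to\CP^1$. Indeed, \eqref{item:generate} and \eqref{item:H1} follow from (L2), Lemma \ref{lem:Z} and \eqref{eq:H1} if $R=\Q_\ell$, and from Lemma \ref{lem:mod-l} if $R=\F_\ell$. Item \eqref{item:constant} follows from (L1), because $H^1(\CP^1,R)=0$.

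Let $\lambda\in H^{2n-1}(X,R)$ be orthogonal to the right hand side of the asserted equality. Then $\lambda|_Y=0$, and $\tau^\ast\lambda$ is orthogonal to $M^n(\tilde X)_R$ by Lemma \ref{lem:M}. So $\tau^\ast\lambda$ vanishes on $\tilde X_U$, which means that it is supported on finitely many fibres. By (L3), it is orthogonal to $\tau^\ast\mu$ for every $\mu\in H^{2n-1}(X,R)$ with $\mu|_Y=0$. Thus $\lambda$ is orthogonal to $\ker(i^\ast)$.

The map $i^\ast i_\ast\colon H^{2n-3}(Y,R)\to H^{2n-1}(Y,R)$ is multiplication by $L$, which is bijective by Lemma \ref{lem:lefschetz}. Hence $\ker(i^\ast)$ and $i_\ast H^{2n-3}(Y,R)$ span $H^{2n-1}(X,R)$, and $\lambda=0$.
\end{proof}

\section{Proof of Theorems \ref{thm:AJ} and \ref{thm:integral}}

\begin{theorem}\label{thm:M}
Assume the Tate conjecture in characteristic $p$. Let $X$ be a smooth projective variety over $k$ and let $n\geq1$. Then $M^n(X)$ has finite index in $T^n(X)$ for every $\ell$, and $M^n(X)=T^n(X)$ for large $\ell$.
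\end{theorem}

\begin{proof}
By Gabber's theorem and Nakayama's lemma, we have to show that $M^n(X)_R=H^{2n-1}(X,R)$ if $R=\Q_\ell$, or if $R=\F_\ell$ and $\ell$ is large. For these $R$, any given rational correspondence respects the subspaces $M^\ast(-)_R$, by Lemma \ref{lem:M}. We argue by induction on $n$. The case $n=1$ is part of Lemma \ref{lem:M}, so let $n\geq2$. Put $d:=\dim X$; we may assume $n\leq d$.

If $d<2n-1$, then $H^{2n-1}(X,R)=L^{2n-1-d}H^{2d-2n+1}(X,R)$ by Lemma \ref{lem:lefschetz}. The claim follows by induction, because $d-n+1<n$.

Let $d=2n-1$. Blowing up a point raises $b_{2n-2}$ by one, and pushforward from the blow-up is surjective on cohomology. We may thus assume that $b_{2n-2}(X)$ is odd. The claim then follows from Proposition \ref{prop:middle} and the induction hypothesis for $Y$.

If $d>2n-1$, let $S\subset X$ be a smooth complete intersection of dimension $2n-1$. The Gysin map $H^{2n-1}(S,R)\to H^{2d-2n+1}(X,R)$ is surjective by the weak Lefschetz theorem. Its composition with $\Lambda_{d-2n+1}$ is a surjection onto $H^{2n-1}(X,R)$ that is induced by a correspondence. So the claim follows from the previous case.
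\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AJ}]
Combine Theorem \ref{thm:M} with item (3) of Lemma \ref{lem:M}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
We may fix $n\geq 1$ and treat the two outer terms of \eqref{eq:HS} separately. For every $\F'$, the cokernel of $a_{\F'}$ is a quotient of $T^n(X)/M^n(X)$. It is therefore annihilated by $\prod_{\ell}[T^n(X):M^n(X)]$, which is finite by Theorem \ref{thm:M}.

For the other term, choose cycles $z_1,\dots,z_b\in\CH^n(X)$ that form a rational basis modulo numerical equivalence, and cycles $z'_1,\dots,z'_b$ of complementary dimension with $D:=\det(z_r\cdot z'_s)\neq0$. Let $\F_1/\F$ be a finite extension, of degree $m$, over which the $z_r$ are defined. By Gabber's theorem, there is an integer $t\geq 1$ that kills the torsion in $H^{2n}(X,\Z_\ell)$ for all $\ell$.

Let $x\in H^{2n}(X,\Z_\ell(n))$ be fixed by $\Gal(k/\F')$. By the Tate conjecture, it is rationally a combination of the classes of the $z_r$. Pairing with the $z'_s$ shows that the coefficients lie in $D^{-1}\Z_\ell$. Hence $tDx$ is a $\Z_\ell$-linear combination of the classes of the $z_r$. Pushing forward from $\F'\F_1$ to $\F'$, we see that $mtDx$ comes from $\CH^n(X_{\F'})\otimes\Z_\ell$. The integer $mtD$ depends neither on $\F'$ nor on $\ell$.
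\end{proof}

\section{Proof of Theorem \ref{thm:abelian} and Corollary \ref{cor:griffiths}}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
We may assume that $U$ is affine and that $1\leq n\leq d:=\dim X$. We use Section \ref{sec:frobenius} with $R=\Q_\ell$ and $\Pi'=\Pi$. Let $V$ be the first cohomology of the fibre of $A$ over the base point. Then $G=\Sp(V)$, and $H^\ast(Y^m,\Q_\ell)$ is the exterior algebra on a sum of copies of $V$. By the first fundamental theorem for the symplectic group, its invariants are generated by those of degree two. These are spanned by the pullbacks of a relatively ample class on $A$ under the homomorphisms $\mathcal Y^m\to A$ given by integral linear combinations of the projections. Hence all $G$-invariant classes on $Y^m$ are $\Q_\ell$-linear combinations of classes of cycles on $\mathcal Y^m$.

For $m=1$, this shows that the image of $H^\ast(X,\Q_\ell)$ in $H^\ast(Y,\Q_\ell)$ is the space of invariants. So $K$ is the sum of the nontrivial irreducible subrepresentations of $H^{2n-2}(Y,\Q_\ell)$. The invariants in complementary degrees pair perfectly, and intersection numbers of cycles are rational. We can thus choose $\mu_s\in\CH^{n-1}(X)_\Q$ and $\mu'_s\in\CH^{d-n}(X)_\Q$ whose restrictions to $Y$ are dual bases of the invariants. By Lemma \ref{lem:M}, the classes $\mu_s$ satisfy hypothesis \eqref{item:constant} of Proposition \ref{prop:criterion}. Hypothesis \eqref{item:H1} is \eqref{eq:H1}.

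To check \eqref{item:generate}, let $W\subset K$ be irreducible. Since $W$ sits in even degree, $-1\in\Sp(V)$ acts trivially on it. Its highest weight thus lies in the root lattice, and so zero is a weight of $W$. By Lemma \ref{lem:covariant}, with $H=H^\ast(Y,\Q_\ell)$, there are an invariant class $u$ on some $Y^{2j+1}$ and an element $\gamma\in\Pi$ such that $\phi_u$ takes values in $W$ and $\phi_u(\gamma)\neq0$. The relative correspondence $P:=\Delta-\sum_s\mu'_s\times\mu_s$, where $\Delta$ is the diagonal, acts on $H^{2n-2}(Y,\Q_\ell)$ as the projector onto $K$. We write $u$ as a combination of cycle classes, apply $P$ in the first factor, and clear denominators. This expresses $\phi_u$ as a linear combination of maps $\phi_Z$ with $Z$ admissible. The $\Q_\ell[\Pi]$-module generated by their values on $\Pi$ therefore meets $W$, and hence contains $W$. This proves \eqref{item:generate}.

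Next, every class of odd degree on $X$ vanishes on every fibre of $f$. For smooth fibres this holds because $-1\in G$. For a singular fibre $X_0$, there is by assumption a surjection $S\to X_0$ from a smooth projective scheme without odd cohomology. The kernel of $H^m(X_0,\Q_\ell)\to H^m(S,\Q_\ell)$ has weights less than $m$, by cohomological descent along a smooth proper hypercover starting with $S$ \cite{dJ}. So for odd $m$, the pure module $H^m(X,\Q_\ell)$ maps to zero in $H^m(X_0,\Q_\ell)$.

Let now $\lambda\in H^{2d-2n+1}(X,\Q_\ell)$ be orthogonal to $M^n(X)$. It vanishes on $Y$, so it is supported on finitely many fibres by Proposition \ref{prop:criterion}. All of $H^{2n-1}(X,\Q_\ell)$ vanishes on these fibres, and so $\lambda=0$ by Poincar\'e duality. Hence $M^n(X)$ has finite index in $T^n(X)$, and Lemma \ref{lem:M} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:griffiths}]
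Let $V_0\subset H^{2n-1}(X,\Q_\ell)$ be the largest Frobenius-stable subspace on which all eigenvalues are divisible by $q^{n-1}$. It has codimension $r$ and does not change if we enlarge $\F_q$. The Frobenius eigenvalues on the first cohomology of a smooth projective curve $C$ are algebraic integers. So every correspondence in $\CH^n(C\times X)$ maps $H^1(C,\Q_\ell)$ to $V_0$. The group of algebraically trivial cycles is generated by the images of divisors of degree zero under such correspondences. Thus \eqref{eq:AJ} induces a map from the Griffiths group to the quotient of $T^n(X)\otimes\Q_\ell/\Z_\ell$ by the image of $V_0$. This quotient is isomorphic to $(\Q_\ell/\Z_\ell)^r$, and the map is surjective by Theorem \ref{thm:AJ} or Theorem \ref{thm:abelian}.
\end{proof}

\end{document}
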